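# AKE principles for all deeply ramified henselian fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Ax–Kochen/Ershov principles for all henselian deeply ramified valued fields of positive characteristic, and in particular for all perfect henselian ones, with no restriction on rank or defect. The invariants are the leading terms and the absolute Galois group, together with the ramification groups of all coarsenings of the valuation. The method also covers semitame fields of mixed characteristic. When the convex subgroups carrying defect do not accumulate from above, the wild part of the Galois group can be replaced by Artin–Schreier classes. If in addition the residue field is algebraically closed and the value group is divisible, we classify the complete theories by coloured linear orders and obtain decidability.

## 1. Introduction

An Ax–Kochen/Ershov principle describes the theory of a henselian valued field through simpler structures attached to it. In residue characteristic $0$, the residue field and the value group suffice [AK, Er]. In characteristic $p$, the same holds for tame fields [Ku16] and for separably tame fields of fixed degree of imperfection [KP, An]. These fields have no separable defect, and the proofs depend on this.

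Deeply ramified fields may have defect. In characteristic $p$ they are the valued fields that are dense in their perfect hull, so they include all perfect valued fields. Jahnke and Kartas [JK] proved AKE principles for perfect henselian fields $(K,v)$ with an element $t$ of positive value such that $\mathcal O_v[1/t]$ is tame. Their invariants are the value group and the ring $\mathcal O_v/(t)$. Jahnke and van der Schaaf [JS] extended this to imperfect fields, and Jahnke, Ketelsen and Vermeulen [JKV] refined the mixed characteristic case.

These results leave two gaps. First, all defect has to lie below $t$, and [JS] exhibits a deeply ramified field in which no such $t$ exists, even after an elementary extension. Second, the defect is not analysed: it is absorbed into $\mathcal O_v/(t)$. Kuhlmann has asked for a model theory of deeply ramified fields, and of perfect henselian fields, along the lines of that of tame fields [Ku25a, Open Problems 5 and 7].

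We close both gaps. To a henselian field $K$ we attach a first-order structure $\mathcal G(K)$. It consists of the absolute Galois group, its action on the leading terms of $\bar K$, and the ramification group of every coarsening of $v$.

**Theorem** (see Corollaries 4.4 and 4.6). *Let $K$ and $K'$ be henselian deeply ramified valued fields of characteristic $p$ with the same degree of imperfection. Then*
$$K\equiv K'\iff \mathcal G(K)\equiv\mathcal G(K').$$
*If $K'$ is a regular extension of $K$, then*
$$K\preceq K'\iff \mathcal G(K)\preceq\mathcal G(K').$$

The second statement also holds for henselian semitame fields of mixed characteristic. We prove a version over base fields (Theorem 4.3) and a criterion for existential closedness (Corollary 4.8) as well.

In characteristic $p$, each Artin–Schreier defect extension determines a convex subgroup of the value group, which we call its *level*. We say that the levels are *isolated* if no level is the intersection of the strictly larger ones. This always holds in finite rank. Under this hypothesis the wild part of $\mathcal G(K)$ reduces to linear algebra (Theorem 5.4). If there are no tame extensions, so that all ramification is defect, we obtain a complete classification.

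**Theorem** (see Theorem 5.5). *Consider the perfect henselian valued fields of characteristic $p$ with algebraically closed residue field, divisible value group and isolated levels. Their complete theories correspond bijectively to the complete theories of an explicit class of coloured linear orders. Their common theory is decidable.*

Nothing is claimed about $\mathbb F_p((t))$, which is not deeply ramified.

The main step is a fixed point theorem for Galois actions on discs in arbitrary rank (Theorem 3.4). Its proof averages with elements of trace one, as Tate does [Ta]. It uses saturation to pass from defect to a tame coarsening, an idea of [JK]. Descent of discs is known for tame extensions (see [DL]), and Temkin studied one-dimensional extensions of deeply ramified fields of rank one [Te]. We combine the fixed point theorem with the uniformization of valued function fields of curves, due to Kuhlmann [Ku19] and Temkin [Te]. Carrying the Galois group through an embedding lemma is modelled on the theory of PAC fields [JaK, CDM]. Levels come from the independent defect of [KR], and their definability is used in [KRS].

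### Notation

Except for base fields, all valued fields are nontrivially valued. All have residue characteristic $p>0$. We write $K^s$, $\bar K$ and $K^{\rm perf}$ for the separable closure, algebraic closure and perfect hull, and put $G_K=\operatorname{Aut}(\bar K/K)$. Degrees of imperfection lie in $\mathbb N\cup\{\infty\}$.

For a fixed henselian $K$, we let $\mathcal O$ and $\mathfrak m$ be the valuation ring of $\bar K$ and its maximal ideal. We identify the primes of $\mathcal O$ with those of $\mathcal O_L$ for $L/K$ algebraic. A prime $\mathfrak p$ defines a coarsening with valuation ring $\mathcal O_{\mathfrak p}$, maximal ideal $\mathfrak p$ and convex subgroup $\Delta_{\mathfrak p}=v(\mathcal O_{\mathfrak p}^\times)$.

The leading term map is $\operatorname{rv}\colon L^\times\to \operatorname{RV}(L)=L^\times/(1+\mathfrak m_L)$. An *embedding* of leading term structures is a group embedding which induces embeddings of the residue fields and of the ordered value groups. Throughout, $\kappa$ is an uncountable cardinal, and *small* means of cardinality less than $\kappa$.

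## 2. Deeply ramified fields and their ramification data

### 2.1. Semitame fields

**Definition 2.1** ([KR]). A valued field $K$ is *semitame* if $vK$ is $p$-divisible and the following holds:

- in characteristic $p$, the field $K$ is dense in $K^{\rm perf}$;
- in characteristic $0$, the Frobenius of $\mathcal O_K/(p)$ is surjective.

In characteristic $p$, and also in rank one, semitame is equivalent to deeply ramified [KR, Theorem 1.2]. Semitame fields of fixed characteristic form an elementary class closed under algebraic extensions [KR, Proposition 1.1 and Theorem 1.5]. Their residue fields are perfect.

### 2.2. Ramification ideals

Let $K$ be henselian. For a prime $\mathfrak p$, put
$$R_{\mathfrak p}=\{\sigma\in G_K:\ \sigma x/x-1\in\mathfrak p\text{ for all }x\in\bar K^\times\}.$$
For $L/K$ finite Galois and $\sigma\in\operatorname{Gal}(L/K)$, let $J_\sigma\subseteq\mathcal O_L$ be the ideal generated by all $\sigma x/x-1$ with $x\in L^\times$. The group $R_{\mathfrak p}$ is the ramification group of the coarsening at $\mathfrak p$, so the following is standard [EP, Chapter 5].

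**Fact 2.2.** *The group $R_{\mathfrak p}$ is a closed normal pro-$p$ subgroup of $G_K$, trivial if $p\notin\mathfrak p$. Its image in $\operatorname{Gal}(L/K)$ is $\{\sigma: J_\sigma\subseteq\mathfrak p\}$. If $p\in\mathfrak p$, then $G_K/R_{\mathfrak p}$ is an extension of the absolute Galois group of $K$'s residue field at $\mathfrak p$ by a group of order prime to $p$.*

The next lemma is a form of the independence of defect proved in [KR].

**Lemma 2.3.** *Let $K$ be henselian and semitame, $L/K$ finite Galois, and $\sigma\in\operatorname{Gal}(L/K)$. Put $J=J_\sigma$.*

1. *We have $J^2=J$. In particular, $J\mathcal O$ is prime or equal to $\mathcal O$.*
2. *If $K$ is $\kappa$-saturated and $0\ne J\ne\mathcal O_L$, then every small subset of $J\mathcal O$ lies in a prime $\mathfrak q\subsetneq J\mathcal O$.*

*Proof.* (1) In characteristic $p$, approximate any $x$ with $\sigma x\ne x$ closely by some $y^p$ with $y\in L$. Then $v(\sigma x/x-1)=p\,v(\sigma y/y-1)$, so $J=J^p$.

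In characteristic $0$, write $x=y^p(1+pz)$ with $y\in L$ and $z\in\mathcal O_L$. As $\sigma z-z\in J$, we get $\sigma x/x-1\in J^p+pJ$. Hence $J=J^p$ or $J=pJ$. In the second case $J$ lies in the prime $\bigcap_n p^n\mathcal O$, so $\sigma=1$ by Fact 2.2, and $J=0$.

A proper idempotent ideal of a valuation ring is prime: if $c^2$ divides $ab$, then $c$ divides $a$ or $b$.

(2) We may assume that the small set lies in $J$. The field $L$ is $\kappa$-saturated, and $J$ is definable in it. By (1) and saturation, there is a nonzero $\pi\in J$ all of whose powers divide every element of the set. Take $\mathfrak q=\bigcap_n\pi^n\mathcal O$. ∎

**Lemma 2.4.** *Let $L/K$ be a finite Galois extension of henselian fields and $P\le\operatorname{Gal}(L/K)$. Let $\mathfrak q$ be a prime with $J_\sigma\not\subseteq\mathfrak q$ for all $1\neq\sigma\in P$. Given $u_\sigma\in\mathcal O_{\mathfrak q}^\times$ for $\sigma\in P$, there is $c\in L^\times$ with*
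$$\sum_{\sigma\in P}u_\sigma\,\sigma(c)/c\in\mathcal O_{\mathfrak q}^\times .$$
*Moreover, some $c\in L\cap\mathcal O_{\mathfrak q}$ satisfies $\sum_{\sigma\in P}\sigma(c)=1$.*

*Proof.* The maps $c\mapsto\sigma(c)/c \bmod\mathfrak q$ are distinct characters of $L^\times$, so they are linearly independent. For the last claim, take all $u_\sigma=1$ and divide $c$ by $\sum_\sigma\sigma(c)$. ∎

**Lemma 2.5.** *If $K$ is henselian and semitame and $L/K$ is finite separable, then $\operatorname{RV}(L)=\operatorname{RV}(\bar K)^{G_L}$.*

*Proof.* The residue field is perfect and the value group is $p$-divisible. So every leading term is $\operatorname{rv}(x)$ for some $x$ in a finite tame Galois extension $M/L$. By Lemma 2.4, some $c\in\mathcal O_M$ has trace $1$ over $L$. If $\operatorname{rv}(x)$ is $G_L$-fixed, then $\operatorname{rv}(\operatorname{Tr}_{M/L}(cx))=\operatorname{rv}(x)$. ∎

### 2.3. Ramification data

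**Definition 2.6.** Let $K_1,K_2$ be henselian. A *morphism of ramification data* from $K_1$ to $K_2$ is a pair $(\theta,\rho)$ consisting of

- a continuous homomorphism $\theta\colon G_{K_2}\to G_{K_1}$, and
- a $G_{K_2}$-equivariant embedding $\rho\colon\operatorname{RV}(\bar K_1)\to\operatorname{RV}(\bar K_2)$,

such that $\theta(R_{\mathfrak p})\subseteq R_{\rho^{-1}\mathfrak p}$ for every prime $\mathfrak p$ of $\bar K_2$. Here $G_{K_2}$ acts on $\bar K_1$ through $\theta$, and $\rho^{-1}\mathfrak p$ is defined through the value groups.

Let $B\subseteq\bar K_1$ be a $G_{K_2}$-stable subfield. An embedding $\psi\colon B\to\bar K_2$ is *compatible* if it is equivariant and $\operatorname{rv}\circ\psi=\rho\circ\operatorname{rv}$. Such an embedding preserves the valuation.

For semitame $K$, we code the data in a many-sorted structure $\mathcal G(K)$. For each $n$ it has a sort for the pairs $(L,\sigma)$, where $L/K$ is Galois of degree at most $n$ and $\sigma\in\operatorname{Gal}(L/K)$. A second sort is the union of the groups $\operatorname{RV}(L)$ over these $L$. There are relations for:

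- restriction and composition of automorphisms, as in [CDM];
- equality, multiplication, addition of residues and comparison of values in $\operatorname{RV}(\bar K)$;
- "$r\in\operatorname{RV}(L)$ and $\sigma r=r'$";
- "$v(r)\ge v(y)$ for some nonzero $y\in J_\sigma$".

By Fact 2.2 and Lemma 2.3, the groups $R_{\mathfrak p}$ and the ideals $J_\sigma$ determine each other. Together with Lemma 2.5, this shows that isomorphisms $\mathcal G(K_1)\cong\mathcal G(K_2)$ are the same as isomorphisms of ramification data.

The Galois extensions of an ultrapower $K^{\mathcal U}$ of degree at most $n$ are the ultraproducts of those of $K$. Hence
$$\mathcal G(K^{\mathcal U})\cong\mathcal G(K)^{\mathcal U}\quad\text{over }\mathcal G(K).\tag{2.1}$$

## 3. Discs over deeply ramified fields

### 3.1. Discs and parameters

Let $\Omega$ be an algebraically closed valued field with valuation ring $\mathcal O$. Write $\mathcal O\{X\}$ for the henselization of $\mathcal O[X]$ at $(\mathfrak m,X)$. It is flat over $\mathcal O$.

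**Lemma 3.1.**

1. *For every prime $\mathfrak p$, the ring $\mathcal O\{X\}/\mathfrak p\mathcal O\{X\}$ is a domain.*
2. *The local $\mathcal O$-homomorphisms $\mathcal O\{X\}\to\mathcal O$ are the evaluations at elements $\xi\in\mathfrak m$. The kernel is generated by $X-\xi$.*
3. *If $u$ is a unit and $\xi\in\mathfrak m$, then $\mathcal O\{X\}=\mathcal O\{\xi+uX\}$.*
4. *The unit group of $\mathcal O\{X\}\otimes_{\mathcal O}\Omega$ is $\Omega^\times\mathcal O\{X\}^\times$.*

*Proof.* The ring in (1) is the henselization of a normal local domain. Part (2) follows from the universal property, and (3) from the Jacobian criterion.

For (4), write $\mathcal O\{X\}$ as a filtered union of local rings $S$ of étale $\mathcal O[X]$-algebras. Then $S/\mathfrak mS$ is a discrete valuation ring. The ring $S_{\mathfrak mS}$ is local-étale over the Gauss valuation ring, so it is a valuation ring with value group $v\Omega$.

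For $s\in S\setminus\mathfrak mS$, the quotient $S/sS$ is flat over $\mathcal O$ [EGA, 11.3.7]. So $s$ is a nonzerodivisor modulo every $c\in\mathcal O$. It follows that $(S\otimes\Omega)\cap S_{\mathfrak mS}=S$. If $g$ is a unit of $S\otimes\Omega$, choose $c\in\Omega$ of the same value as $g$. Then $g/c$ and $c/g$ both lie in $S$. ∎

**Definition 3.2.** A *disc* is an $\mathcal O$-algebra of the form
$$D=\varinjlim_{\varepsilon\in\mathcal E}\mathcal O\{Y/\varepsilon\},$$
where $\emptyset\ne\mathcal E\subseteq\Omega^\times$ is ordered by increasing value. Any $Y\in D_\Omega:=D\otimes_{\mathcal O}\Omega$ giving such a presentation is a *parameter*, with *radii* $\mathcal E$. A *point* of $D$ is a local $\mathcal O$-homomorphism $y\colon D\to\mathcal O$. We extend points to $D_\Omega$ and write $f(y)$ for $y(f)$.

By Lemma 3.1, $D$ and all $D/\mathfrak pD$ are domains, and $D_\Omega^\times=\Omega^\times D^\times$.

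**Lemma 3.3.** *Let $Y$ be a parameter of $D$ with radii $\mathcal E$.*

1. *The map $y\mapsto Y(y)$ is a bijection from the points onto $\{\eta: v\eta>v\mathcal E\}$. If $x$ is the zero of $Y$, then $\ker x=\bigcup_\varepsilon (Y/\varepsilon)D$.*
2. *If $\nu\in D^\times$ and $e\in\Omega$ with $ve>v\mathcal E$, then $e+\nu Y$ is a parameter with radii $\mathcal E$.*
3. *Every parameter equals $e+\nu Y$ for unique $e\in\Omega$ and $\nu\in\Omega^\times D^\times$.*

*Proof.* Parts (1) and (2) follow from Lemma 3.1(2) and (3). Let $Y'$ be another parameter. By (1) and (2), both $Y$ and $Y'-Y'(x)$ generate the kernel of $x$ on the domain $D_\Omega$. So they differ by a unit of $D_\Omega$. ∎

### 3.2. Fixed points

**Theorem 3.4.** *Let $K$ be a $\kappa$-saturated henselian semitame field, $\Omega=\bar K$ and $G=G_K$. Let $G$ act on a disc $D$ by ring automorphisms extending its action on $\mathcal O$. Assume:*

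(a) *some parameter has an open stabilizer and a small set of radii;*

(b) *for every prime $\mathfrak p$, the group $R_{\mathfrak p}$ acts trivially on $D/\mathfrak pD$.*

*Then $D$ has a $G$-invariant parameter with a small set of radii. Its zero is a $G$-fixed point.*

*Proof.* Choose a parameter $Y$ with a small set $\mathcal E$ of radii, fixed by an open normal subgroup $N$ of least possible index. Let $x$ be the zero of $Y$, and write $H=G/N=\operatorname{Gal}(L/K)$. Suppose that $H\neq1$.

Each $\sigma Y$ is a parameter, so Lemma 3.3 gives
$$\sigma Y=e_\sigma+\nu_\sigma Y,\qquad e_\sigma\in\Omega,\quad \nu_\sigma\in\Omega^\times D^\times\qquad(\sigma\in H).$$
Put $I_\sigma=J_\sigma\mathcal O\cap\mathfrak m$, which is prime by Lemma 2.3. Call $\sigma$ *wild* if $J_\sigma\neq\mathcal O_L$. By Fact 2.2, a wild $\sigma$ has $p$-power order and lifts to $R_{I_\sigma}$. We always use such a lift.

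*Claim 1: $e_\sigma/\varepsilon\in\nu_\sigma(x)I_\sigma$ for all $\varepsilon\in\mathcal E$.*

The zero of $\sigma Y$ is the point $x'=\sigma\circ x\circ\sigma^{-1}$. Thus $e_\sigma=-\nu_\sigma(x')Y(x')$, and $\nu_\sigma(x')$ has the same value as $\nu_\sigma(x)$. We always have $Y(x')/\varepsilon\in\mathfrak m$. If $\sigma$ is wild, then (b) shows that $x'\equiv x$ modulo $I_\sigma$, so $Y(x')/\varepsilon\in I_\sigma$.

*Claim 2: $\nu_\sigma\in D^\times$ for all $\sigma$, and $\nu_\sigma\in1+I_\sigma D$ if $\sigma$ is wild.*

Let $\sigma,\tau\in G$ and put $\mu=\sigma(\nu_\tau)$. By Lemma 3.3(1), we have $\mu=\mu(x)(1+gY/\varepsilon)$ for some $g\in D$ and $\varepsilon\in\mathcal E$. Therefore
$$\sigma\tau Y=\sigma(e_\tau)+\mu\,(e_\sigma+\nu_\sigma Y)=\bigl(\sigma(e_\tau)+\mu(x)e_\sigma\bigr)+\bigl(\mu\nu_\sigma+\mu(x)g\,e_\sigma/\varepsilon\bigr)Y .$$
By Claim 1,
$$\nu_{\sigma\tau}\in\sigma(\nu_\tau)\,\nu_\sigma\,(1+I_\sigma D).\tag{3.1}$$
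So $\sigma\mapsto v(\nu_\sigma(x))$ is a homomorphism from $H$ to an ordered group. It is trivial, and hence $\nu_\sigma\in D^\times$.

Let $\sigma\neq1$ be wild, of order $q$. Then (3.1) and (b) give $1=\nu_{\sigma^q}\equiv\nu_\sigma^q$ modulo $I_\sigma D$. As $D/I_\sigma D$ is a domain of characteristic $p$, we get $\nu_\sigma\equiv1$.

*Case 1: some $\sigma\neq1$ is wild.* Let $J$ be the smallest of the ideals $J_\sigma$ with $\sigma\ne1$. Put $P=\{\sigma\in H:J_\sigma\subseteq J\}$, a nontrivial normal subgroup. By the two claims and Lemma 2.3(2), there is a prime $\mathfrak q\subsetneq J\mathcal O$ with
$$e_\sigma\in\varepsilon\mathfrak q,\qquad\nu_\sigma\in1+\mathfrak qD\qquad(\sigma\in P,\ \varepsilon\in\mathcal E).$$
By Lemma 2.4, choose $c\in L\cap\mathcal O_{\mathfrak q}$ with $\sum_{\sigma\in P}\sigma(c)=1$. Since $\mathfrak q$ is an ideal of $\mathcal O_{\mathfrak q}$, we obtain
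$$Y':=\sum_{\sigma\in P}\sigma(cY)=e+\nu Y,\qquad \nu\in1+\mathfrak qD,\qquad e\in\bigcap_\varepsilon\varepsilon\mathfrak q .$$
By Lemma 3.3(2), $Y'$ is a parameter with radii $\mathcal E$. It is fixed by the preimage of $P$ in $G$, contradicting the choice of $N$.

*Case 2: no $\sigma\neq1$ is wild.* By Lemma 2.4 with $\mathfrak q=\mathfrak m$, choose $c\in L^\times$ such that $\sum_\sigma\nu_\sigma(x)\sigma(c)/c$ is a unit. Put $Y'=\sum_{\sigma\in H}\sigma(cY)$. The two claims give $Y'/c=e+\nu Y$ with $\nu\in D^\times$ and $ve>v\mathcal E$. So $Y'$ is a $G$-invariant parameter with radii $c\mathcal E$, again a contradiction. ∎

## 4. AKE principles for deeply ramified fields

We use the following uniformization theorem [Te, Theorem 2.1.8]; see also [Ku19].

**Fact.** *Let $A$ be an algebraically closed valued field, and let $B/A$ be a finitely generated extension of valued fields of transcendence degree one. Then there is a transcendental $T\in B$ such that $\mathcal O_B$ is a localization of an étale $\mathcal O_{A(T)}$-algebra.*

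In particular $\mathcal O_B$ is flat over $\mathcal O_{A(T)}$, and $vB=vA(T)$.

For the next two statements, fix the following setting.

- $K_1$ is henselian, and $K_2$ is henselian, semitame and $\kappa$-saturated.
- $(\theta,\rho)$ is a morphism of ramification data from $K_1$ to $K_2$.
- $F\subseteq K_1$ is a small subfield, and $\phi\colon\bar F\to\bar K_2$ is a compatible embedding with $\phi(F)\subseteq K_2$.

Put $\Omega=\bar K_2$, $G=G_{K_2}$ and $A=\bar F$. We identify $A$ with $\phi(A)$.

**Lemma 4.1.** *Let $a\in K_1$ be transcendental over $F$, let $B_0/F(a)$ be finite Galois, and put $B=B_0.A$. As $\psi$ runs through the compatible extensions of $\phi$ to $B$, the values $\psi(a)$ cover a nonempty open subset of $K_2$.*

*Proof.* Choose $T\in B$ as in the Fact.

*Step 1: an embedding inducing $\rho$.* For $b\in A$, consider the open ball
$$\mathfrak B_b=\{\tau\in\Omega:\operatorname{rv}(\tau-b)=\rho(\operatorname{rv}(T-b))\}.$$
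If $v(T-b')\ge v(T-b)$, then $\mathfrak B_{b'}\subseteq\mathfrak B_b$. To see this, divide the identity $T-b=(T-b')+(b'-b)$ by $T-b$, take residues and apply $\rho$.

Let $L/K_2$ be a finite Galois extension such that $G_L$ fixes $T$. For $\sigma\in G_L$ we have $v(T-\sigma b)=v(T-b)$, so $\sigma\mathfrak B_b=\mathfrak B_{\sigma b}=\mathfrak B_b$. Pick $\beta\in\mathfrak B_b$, let $Z$ be a variable, and put $X=(Z-\beta)/(\beta-b)$. Then $G_L$ acts on the disc $\mathcal O\{X\}$, fixing $Z$.

Let $\sigma\in G_L\cap R_{\mathfrak p}$. As $\sigma b-b=(T-b)-\sigma(T-b)$, the definition of a morphism gives $\sigma b-b\in(\beta-b)\mathfrak p$. Also $\sigma(\beta-b)-(\beta-b)\in(\beta-b)\mathfrak p$. Hence $\sigma\beta-\beta\in(\beta-b)\mathfrak p$, and $\sigma X\equiv X$ modulo $\mathfrak p$. So Theorem 3.4 applies over $L$, and $\mathfrak B_b$ meets $L^{\rm perf}$. By density, it meets $L$.

The sets $\mathfrak B_b\cap L$ form a small chain of nonempty definable subsets of $L$. By saturation they have a common point $\tau$. Since $A$ is algebraically closed, $T\mapsto\tau$ defines an embedding $A(T)\to\Omega$ inducing $\rho$. By Hensel's lemma, it extends to an embedding $x\colon B\to\Omega$ inducing $\rho$ on the residue field. As $vB=vA(T)$, we have $\operatorname{rv}\circ x=\rho\circ\operatorname{rv}$.

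*Step 2: the disc of all such embeddings.* Let $S\subseteq B\otimes_A\Omega$ be the $\mathcal O$-algebra generated by the elements
$$\hat b=b\otimes x(b)^{-1}\qquad(b\in B^\times).$$
Let $\mathfrak n$ be the maximal ideal generated by $\mathfrak m$ and all $\hat b-1$. It is the kernel of the residue of $x$. Let $D$ be the henselization of $S$ at $\mathfrak n$. The local $\mathcal O$-homomorphisms $D\to\mathcal O$ are exactly the $A$-embeddings $B\to\Omega$ inducing $\rho$.

Define $S_0$ in the same way for $A(T)$. Put $Y=T\otimes1-1\otimes\tau$ and $\mathcal E=\{\tau-b:b\in A\}$. Then $S_0$ is generated by the elements $(1+Y/\varepsilon)^{\pm1}$ with $\varepsilon\in\mathcal E$. So its henselization at $\mathfrak n\cap S_0$ is $\varinjlim\mathcal O\{Y/\varepsilon\}$.

The natural map $S_0\otimes_{\mathcal O_{A(T)}}\mathcal O_B\to B\otimes_A\Omega$ is injective by flatness. Its image is $S$, because $B^\times=A(T)^\times\mathcal O_B^\times$. Thus $S$ is a localization of an étale $S_0$-algebra, with the same residue field at $\mathfrak n$. Hence $D=\varinjlim\mathcal O\{Y/\varepsilon\}$ is a disc.

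*Step 3: a fixed point.* The group $G$ acts diagonally on $B\otimes_A\Omega$. Since $\rho$ is equivariant, $\sigma(\hat b)\in(1+\mathfrak m)\,\widehat{\sigma b}$. So $G$ preserves $S$ and $\mathfrak n$, and it acts on $D$. The fixed points of $D$ are the compatible extensions of $\phi$ to $B$.

The parameter $Y$ has an open stabilizer, and $\mathcal E$ is small. Let $\sigma\in R_{\mathfrak p}$ and $b\in B^\times$, and write $\sigma b/b=1+\delta$. Then $x(\delta)\in\mathfrak p$, so $\delta\otimes1\in\mathfrak pS$. Consequently
$$\sigma(\hat b)=\hat b\,(1+\delta\otimes1)\,\frac{x(b)}{\sigma(x(b))}\equiv\hat b\pmod{\mathfrak pS}.$$
Thus $\sigma$ acts trivially on $S/\mathfrak pS$, and hence on its henselization $D/\mathfrak pD$. By Theorem 3.4, there is a $G$-invariant parameter $Y'$ with a small set $\mathcal E'$ of radii. Let $y$ be its zero.

*Step 4: moving the image of $a$.* Write $a-a(y)=gY'$ with $g\in D_\Omega$. Since $B/A(a)$ is separable, the derivation $d/da$ is defined on $B$ and extends to $D_\Omega$. Applying it and evaluating at $y$ shows that $g(y)\neq0$.

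By saturation, choose $\varepsilon'\in K_2^\times$ with $v\varepsilon'>v\mathcal E'$, and of value so large that $g/g(y)$ becomes a unit in $\mathcal O\{Y'/\varepsilon'\}$. Then $a-a(y)$ is a parameter of this smaller disc. So $a$ maps the $G$-stable set of points with $vY'>v\varepsilon'$ bijectively onto an open ball around $a(y)$.

As $a$ is $G$-invariant, the preimage of each $K_2$-point of this ball is $G$-fixed. There are such $K_2$-points, because $a(y)\in K_2^{\rm perf}$ and $K_2$ is dense in $K_2^{\rm perf}$. ∎

**Proposition 4.2** (Embedding lemma).

1. *Let $a\in K_1$ be transcendental over $F$. Then $\phi$ extends to a compatible embedding $\psi$ of $\overline{F(a)}$ with $\psi(a)\in K_2$. In characteristic $p$, if $C\subseteq K_2$ is small and $K_2^p(C)\ne K_2$, we can arrange that $\psi(a)\notin K_2^p(C)$.*
2. *Let $F\subseteq E\subseteq K_1$ with $E$ small and $E/F$ separable. Then $\phi$ extends to a compatible embedding $\psi$ of $\bar E$ with $\psi(E)\subseteq K_2$.*

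*Proof.* In (1), put $E=F(a)$. In both parts it suffices to define $\psi$ on $E^s$, since the unique extension to $\bar E$ is again compatible.

For each $b\in E^s$, choose a finite Galois extension $L_b/K_2$ such that $G_{L_b}$ fixes $b$. Any $\psi$ as required sends $b$ into $L_b$. The fields $L_b$ and their composita, with their valuations and automorphisms, are interpretable in $K_2$ with parameters. So the requirements on the family $(\psi(b))_b$ form a small partial type over $K_2$; for the leading term conditions, use Lemma 2.5. It suffices to show that this type is finitely satisfiable.

For (1), this follows from Lemma 4.1, because a proper subfield of $K_2$ has empty interior.

For (2), we may now assume that $E/F$ is finitely generated. Apply (1) successively to the elements of a separating transcendence basis. The image of $E$ is then $G$-fixed and separable over $K_2$, so it lies in $K_2$. ∎

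We can now prove the principle from which the others follow.

**Theorem 4.3.** *Let $K_1,K_2$ be henselian semitame fields with the same degree of imperfection. Let $F$ be a common valued subfield over which both are separable. The following are equivalent:*

1. *$K_1\equiv_FK_2$;*
2. *after replacing $K_1,K_2$ by elementary extensions, there are an isomorphism of their ramification data and a compatible $F$-embedding of $\bar F\subseteq\bar K_1$ into $\bar K_2$.*

*Proof.* If (1) holds, then $K_1$ and $K_2$ have $F$-isomorphic ultrapowers by the Keisler–Shelah theorem. This gives (2).

Assume (2), and fix $\kappa>|F|+\aleph_0$. By (2.1), we may pass to ultrapowers and assume that both fields are $\kappa$-saturated. Consider the compatible isomorphisms $\phi\colon\bar F_1\to\bar F_2$ with $\phi(F_1)=F_2$, where $F_i\subseteq K_i$ is small and $K_i/F_i$ is separable. We show that their restrictions to $F_1$ form a back-and-forth system.

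By symmetry, it suffices to extend $\phi$ to a given $b\in K_1$. Choose a small $E\preceq K_1$ containing $F_1(b)$. In characteristic $0$, apply Proposition 4.2(2) to $E/F_1$.

In characteristic $p$, let $C$ be a $p$-basis of $E$ over $F_1$. It is algebraically independent over $F_1$, and $E/F_1(C)$ is separable. Using Proposition 4.2(1), extend $\phi$ to the elements of $C$ one at a time, keeping their images $p$-independent over $F_2$ in $K_2$. If the degree of imperfection is finite, this is possible because $|C|$ is the relative degree of imperfection of $K_2/F_2$. If it is infinite, it is possible by saturation.

Now Proposition 4.2(2) gives a compatible $\psi$ on $\bar E$ with $\psi(E)\subseteq K_2$. A $p$-basis of $F_2$ together with $\psi(C)$ is a $p$-basis of $\psi(E)$, and it is $p$-independent in $K_2$. Hence $K_2/\psi(E)$ is separable, as required. ∎

### Elementary substructures

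A regular extension $K\subseteq K'$ induces a map $\mathcal G(K)\to\mathcal G(K')$, sending $L$ to $L.K'$.

**Corollary 4.4.** *Let $K\subseteq K'$ be a regular extension of henselian semitame fields with the same degree of imperfection. Then $K\preceq K'$ if and only if $\mathcal G(K)\preceq\mathcal G(K')$.*

*Proof.* If $K\preceq K'$, then $K$ and $K'$ have $K$-isomorphic ultrapowers. By regularity, the isomorphism extends to the algebraic closures so as to fix $\bar K$. Now use (2.1).

Conversely, the Keisler–Shelah theorem and (2.1) give an isomorphism $\mathcal G(K^{\mathcal U})\cong\mathcal G(K'^{\,\mathcal U})$ over $\mathcal G(K)$. The identity of $\bar K$ is compatible with it, so Theorem 4.3 applies with $F=K$. ∎

**Corollary 4.5.** *Let $K\subseteq K'$ be a separable extension of henselian semitame fields with the same degree of imperfection. If $K$ is dense in $K'$, then $K\preceq K'$. In particular, every dense extension of perfect henselian valued fields of characteristic $p$ is elementary.*

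*Proof.* By Krasner's lemma, $L\mapsto L.K'$ is a bijection on finite Galois extensions which preserves Galois groups. Since $L$ is dense in $L.K'$, the leading terms and the values of the ideals $J_\sigma$ are unchanged. So $\mathcal G(K)\to\mathcal G(K')$ is an isomorphism. ∎

### Elementary equivalence

**Corollary 4.6.** *Let $K_1,K_2$ be henselian deeply ramified fields of characteristic $p$ with the same degree of imperfection. Then $K_1\equiv K_2$ if and only if $\mathcal G(K_1)\equiv\mathcal G(K_2)$.*

*Proof.* By the Keisler–Shelah theorem and (2.1), it suffices to show that an isomorphism $(\theta,\rho)$ of ramification data implies $K_1\equiv K_2$. The action of $\rho$ on residue fields defines a compatible embedding of $\bar{\mathbb F}_p$. Apply Theorem 4.3 with $F=\mathbb F_p$. ∎

**Remark 4.7.** It is asked in [JS] whether, for the imperfect fields considered there, $(vK,vt)$ and $\mathcal O_K/(t)$ determine the theory of $(K,v,t)$. They do not. Both $K^p$ and its complement are dense, so each contains an element of value $vt$, and these two elements have the same invariants. Theorem 4.3, over a base field containing $t$, gives a statement with constants.

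### Existential closedness

Here the larger field need not be deeply ramified.

**Corollary 4.8.** *Let $K$ be henselian and semitame, and let $K'$ be a henselian regular extension of $K$. Then $K\preceq_\exists K'$ if and only if, for some $K^*\succeq K$, there is a morphism of ramification data from $K'$ to $K^*$ for which the inclusion of $\bar K$ is compatible.*

*Proof.* A $K$-embedding $K'\to K^*$ extends to the algebraic closures so as to fix $\bar K$, and it induces such a morphism. Conversely, we may enlarge $K^*$ to be $|K'|^+$-saturated. Proposition 4.2(2) then embeds $K'$ into $K^*$ over $K$. ∎

## 5. Artin–Schreier data and applications

From now on, all fields are henselian and deeply ramified of characteristic $p$. We write $\wp(b)=b^p-b$.

### 5.1. Levels

Put $R=R_{\mathfrak m}$, and let $G^t=G_K/R$ be the tame Galois group. By Fact 2.2 and [Se, II.2.2], every $G_K/R_{\mathfrak p}$ has $p$-cohomological dimension at most one. We use three standard consequences [Se, I.3.4 and I.4.2].

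- **(P1)** Homomorphisms from $G_K/R_{\mathfrak p}$ lift along surjections with pro-$p$ kernel.
- **(P2)** The group $R/R_{\mathfrak p}$ is free pro-$p$.
- **(P3)** A homomorphism from a pro-$p$ group to a free pro-$p$ group which is bijective on $H^1(-,\mathbb F_p)$ is an isomorphism.

Let $V=H^1(R,\mathbb F_p)$, a discrete $G^t$-module. Let $V_{\mathfrak p}=H^1(R/R_{\mathfrak p},\mathbb F_p)\subseteq V$.

Let $L/K$ be a finite tame Galois extension. An Artin–Schreier extension of $L$ is tame for the coarsening at $\mathfrak p$ exactly when it is unramified there. This means that its class lies in $\wp L+(L\cap\mathcal O_{\mathfrak p})$. By inflation–restriction, we therefore have
$$V^{G_L}=L/(\wp L+\mathcal O_L).$$

**Definition 5.1.** Let $0\neq\chi\in V$ be represented by $a\in L$. Its *level* is
$$\Delta_\chi=\{\gamma\in v\bar K:\ |\gamma|<-v(a-\wp b)\text{ for all }b\in L\}.$$
We say that $K$ has *isolated levels* if for each level $\Delta$ there is $\gamma\notin\Delta$ which lies in every level strictly containing $\Delta$.

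**Lemma 5.2.** *The set $\Delta_\chi$ is a proper convex subgroup, and $\chi\in V_{\mathfrak p}$ if and only if $\Delta_\chi\subsetneq\Delta_{\mathfrak p}$. In particular, $\Delta_\chi$ depends only on $\chi$.*

*Proof.* The set $\Sigma$ of all $-v(a-\wp b)$ consists of positive elements. Given $a'=a-\wp b$, choose $y\in L$ with $v(a'-y^p)>0$. Then $v(a'-\wp y)=v(a')/p$. So $\Sigma$ is closed under division by $p$, and $\Delta_\chi$ is a proper convex subgroup. Finally, $\chi\in V_{\mathfrak p}$ exactly when $\Sigma$ meets $\Delta_{\mathfrak p}$. ∎

The *Artin–Schreier data* of $K$ are the group $G^t$, its actions on $\operatorname{RV}(\bar K)$ and on $V$, and the relation $\gamma\in\Delta_\chi$. We code them in a structure $\mathcal A(K)$, defined like $\mathcal G(K)$ but using only tame $L$. It has additional sorts for the groups $L/(\wp L+\mathcal O_L)$, with their Galois actions and the level relation. As in (2.1), $\mathcal A$ commutes with ultrapowers.

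### 5.2. Recovering the wild Galois group

**Proposition 5.3.** *Let $K_1,K_2$ be countable, with isolated levels. Every isomorphism of their Artin–Schreier data is induced by an isomorphism of their ramification data.*

*Proof.* Identify the two sets of Artin–Schreier data. Write $G_i$, $R_i$ and $R_{i,\mathfrak p}$ for the groups attached to $K_i$, and let $\Phi$ be the Frattini subgroup of $R_2$.

By (P1), the quotient of $G_i$ by the Frattini subgroup of $R_i$ is $V^\vee\rtimes G^t$. This gives a homomorphism $\theta_0\colon G_1\to G_2/\Phi$. Call a homomorphism from $G_1$ to a quotient of $G_2$ *filtered* if it maps each $R_{1,\mathfrak p}$ into the image of $R_{2,\mathfrak p}$. The map $\theta_0$ is filtered, since both groups map onto the annihilator of $V_{\mathfrak p}$.

As $K_2$ is countable, there is a finite or infinite chain $\Phi=M_0\supseteq M_1\supseteq\cdots$ of closed normal subgroups of $G_2$ with trivial intersection, such that each $M_n/M_{n+1}$ is a finite minimal normal subgroup of $G_2/M_{n+1}$. We show that a filtered $\theta_n\colon G_1\to G_2/M_n$ has a filtered lift to $\bar G=G_2/M_{n+1}$.

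Put $Z=M_n/M_{n+1}$, and let $\bar R_{\mathfrak p}\subseteq\bar G$ be the image of $R_{2,\mathfrak p}$. Let $\mathcal P$ be the set of primes with $\bar R_{\mathfrak p}\cap Z=1$. It contains $0$. For all other primes, $Z\subseteq\bar R_{\mathfrak p}$ by minimality.

*Claim: there is $\mathfrak q\in\mathcal P$ with $R_{i,\mathfrak p}\subseteq R_{i,\mathfrak q}$ for all $\mathfrak p\in\mathcal P$ and $i=1,2$.*

Let $\mathfrak p_0=\bigcup\mathcal P$. We may assume that $\mathfrak p_0\notin\mathcal P$. Then $\Delta_{\mathfrak p_0}$ is the intersection of the strictly larger groups $\Delta_{\mathfrak p}$ with $\mathfrak p\in\mathcal P$.

Suppose that $\Delta_{\mathfrak p_0}$ is not a level. By Lemma 5.2, $V_{\mathfrak p_0}=\bigcap_{\mathcal P}V_{\mathfrak p}$. By (P2) and (P3), $R_{2,\mathfrak p_0}$ is then the closure of $\bigcup_{\mathcal P}R_{2,\mathfrak p}$. For every prime, the five-term exact sequence and (P2) give
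$$R_{2,\mathfrak p}\cap\Phi=\overline{R_{2,\mathfrak p}^{\,p}\,[R_{2,\mathfrak p},R_2]}.$$
So $R_{2,\mathfrak p_0}\cap\Phi$ is the closure of $\bigcup_{\mathcal P}(R_{2,\mathfrak p}\cap\Phi)$. Its image in the finite group $\Phi/M_{n+1}$ contains $Z$. Hence $Z\subseteq\bar R_{\mathfrak p}$ for some $\mathfrak p\in\mathcal P$, a contradiction.

Thus $\Delta_{\mathfrak p_0}$ is a level. Let $\gamma$ witness its isolation, and choose $\mathfrak q\in\mathcal P$ with $\gamma\notin\Delta_{\mathfrak q}$. For $\mathfrak q\subseteq\mathfrak p\in\mathcal P$, Lemma 5.2 gives $V_{\mathfrak p}=V_{\mathfrak q}$. So $R_{i,\mathfrak p}=R_{i,\mathfrak q}$ by (P3), which proves the claim.

By (P1), the map $G_1/R_{1,\mathfrak q}\to\bar G/Z\bar R_{\mathfrak q}$ induced by $\theta_n$ lifts to $\bar G/\bar R_{\mathfrak q}$. Since $Z\cap\bar R_{\mathfrak q}=1$, we have
$$\bar G=(\bar G/Z)\times_{\bar G/Z\bar R_{\mathfrak q}}(\bar G/\bar R_{\mathfrak q}).$$
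So we obtain a lift $\theta_{n+1}$ of $\theta_n$ which maps $R_{1,\mathfrak q}$ into $\bar R_{\mathfrak q}$. For $\mathfrak p\in\mathcal P$, it maps $R_{1,\mathfrak p}$ into $\bar R_{\mathfrak q}\cap Z\bar R_{\mathfrak p}=\bar R_{\mathfrak p}$. For $\mathfrak p\notin\mathcal P$, it maps $R_{1,\mathfrak p}$ into $Z\bar R_{\mathfrak p}=\bar R_{\mathfrak p}$. Hence $\theta_{n+1}$ is filtered.

In the limit we get a filtered $\theta\colon G_1\to G_2$ inducing the identity on $G^t$ and on $V$. By (P3), each map $R_1/R_{1,\mathfrak p}\to R_2/R_{2,\mathfrak p}$ is an isomorphism, including the one for $\mathfrak p=0$. So $\theta$ is an isomorphism matching all ramification groups. It respects the actions on leading terms, since these factor through $G^t$. ∎

**Theorem 5.4.** *Let $K_1,K_2$ have isolated levels and the same degree of imperfection. Then $K_1\equiv K_2$ if and only if $\mathcal A(K_1)\equiv\mathcal A(K_2)$.*

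*Proof.* The forward implication follows by taking isomorphic ultrapowers.

For the converse, isolation passes to ultrapowers, since witnesses can be chosen componentwise. So we may assume that there is an isomorphism $f\colon\mathcal A(K_1)\to\mathcal A(K_2)$.

Each element of $\mathcal A(K_i)$ lies in $\mathcal A(K')$ for all $K'\preceq K_i$ containing a suitable finite tuple. Closing off in countably many steps, we find countable $K_i'\preceq K_i$ with $f(\mathcal A(K_1'))=\mathcal A(K_2')$, and such that $v\bar K_i'$ contains isolation witnesses for all levels of $K_i'$. Now apply Proposition 5.3 and Corollary 4.6. ∎

### 5.3. Fields without tame extensions

Assume that $K$ has algebraically closed residue field and divisible value group $\Gamma$. Then $G^t=1$ and $V=K/\wp K$. In particular, having isolated levels is a first-order property, and we assume that it holds.

Call two positive elements of $\Gamma$ equivalent if they lie in the same levels. The classes form a linear order $I$. Each $i\in I$ gives convex subgroups $\Gamma_{<i}\subsetneq\Gamma_{\le i}$, generated by the classes below $i$ and by those up to $i$. By isolation, every level has the form $\Gamma_{<i}$. Put
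$$m(i)=\dim_{\mathbb F_p}\ \{\chi:\Delta_\chi\subseteq\Gamma_{<i}\}\big/\{\chi:\Delta_\chi\subsetneq\Gamma_{<i}\}\ \in\mathbb N\cup\{\infty\},$$
where both sets include $0$. They are subgroups by Lemma 5.2.

The *defect chain* of $K$ is the order $I$ with predicates for the sets $m^{-1}(n)$, $n\in\mathbb N$. It is uniformly interpretable in $K$. It is nonempty and satisfies
$$\text{if } i<i',\text{ then } m(j)\neq0\text{ for some } j\text{ with } i<j\le i'.\tag{$*$}$$

**Theorem 5.5.** *Consider the henselian deeply ramified fields of characteristic $p$ with algebraically closed residue field, divisible value group and isolated levels.*

1. *Two of them are elementarily equivalent if and only if they have the same degree of imperfection and elementarily equivalent defect chains.*
2. *Every nonempty countable chain $(I,m)$ satisfying $(*)$ is the defect chain of a perfect such field.*
3. *The common theory of the perfect such fields is decidable.*

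*Proof.* (1) Only the converse needs proof. We may assume that the pair $(K_1,K_2)$ is countable and recursively saturated. Then any two elementarily equivalent structures interpreted in the pair are isomorphic [CK, §2.4]. So the residue fields are isomorphic, and so are the defect chains. For corresponding $i$, the divisible ordered groups $\Gamma_{\le i}/\Gamma_{<i}$ are isomorphic too.

A valued vector space of countable dimension has a valuation basis [Br]. Hence, in both fields,
$$\Gamma\cong\bigoplus_{i\in I}\Gamma_{\le i}/\Gamma_{<i}\quad\text{lexicographically},\qquad V\cong\bigoplus_{i\in I}\mathbb F_p^{(m(i))}.$$
Here the level of an element of $V$ is $\Gamma_{<i}$ for the largest $i$ in its support. Also $\operatorname{RV}(K)\cong (Kv)^\times\times\Gamma$, because $(Kv)^\times$ is divisible. So the Artin–Schreier data are isomorphic, and Proposition 5.3 and Corollary 4.6 apply.

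(2) Order $\Gamma=\bigoplus_{i\in I}\mathbb Qe_i$ so that $0<e_i\ll e_{i'}$ for $i<i'$. Give $F=\bar{\mathbb F}_p(s_i:i\in I)$ the valuation with $v(s_i)=e_i$. Let $K_0$ be the maximal tame extension of the perfect hull of the henselization of $F$. It is countable, with value group $\Gamma$ and residue field $\bar{\mathbb F}_p$. Let $\mathfrak p_i$ be the prime corresponding to $\Gamma_{<i}$.

Let $U_i$ be the $\mathbb F_p$-span of the $s_i^{-n}$ with $n>0$ prime to $p$. For the coarsening at $\mathfrak p_i$, a nonzero element of $U_i$ has a negative value which is not divisible by $p$ in the value group of $F$. So its Artin–Schreier character is nontrivial on $R_{\mathfrak p_i}$. It is trivial on $R_{\mathfrak p}$ for every $\mathfrak p\subsetneq\mathfrak p_i$. Thus $U_i$ is an infinite-dimensional space of characters of $G_{K_0}$, and its nonzero elements have level $\Gamma_{<i}$.

Choose a finite or infinite sequence $i_1,i_2,\dots$ in which each $i$ occurs $m(i)$ times. Fix a descending neighbourhood basis $N_1\supseteq N_2\supseteq\cdots$ of open normal subgroups of $G_{K_0}$. We choose inductively
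$$\chi_j\in U_{i_j},\qquad g_j\in N_j\cap R_{\mathfrak p_{i_j}},\qquad\text{with }\chi_j(g_l)=\delta_{jl}.$$
At stage $j$, the group $N=N_j\cap R_{\mathfrak p_{i_j}}\cap\bigcap_{l<j}\ker\chi_l$ is open in $R_{\mathfrak p_{i_j}}$. So only a finite-dimensional subspace of $U_{i_j}$ vanishes on $N$. Pick $\chi_j\in U_{i_j}$ outside this subspace and vanishing on $g_1,\dots,g_{j-1}$. Then pick $g_j\in N$ with $\chi_j(g_j)=1$.

Let $K$ be the fixed field of all the $g_j$. It is perfect, with value group $\Gamma$ and residue field $\bar{\mathbb F}_p$. Every character of $G_K$ vanishes on almost all $g_j$, so the $\chi_j$ form a basis of $K/\wp K$. The ramification groups of $K$ are the groups $R_{\mathfrak p}\cap G_K$. Evaluating at the $g_j$ shows that the level of a nonzero combination of the $\chi_j$ is the largest $\Gamma_{<i_j}$ occurring in it. These levels are isolated, and by $(*)$ the defect chain is $(I,m)$.

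(3) The class has a recursive axiomatization. By (1) and compactness, each sentence is equivalent in this class to a sentence about the defect chain. We can find such a sentence by enumerating proofs. By (2), it holds throughout the class if and only if it holds in all nonempty countable chains satisfying $(*)$. This is decidable, because the theory of countable linear orders with finitely many unary predicates is decidable [Ra]. ∎

Fields with prescribed convex subgroups carrying defect were constructed by Kuhlmann [Ku25b]. Part (2) also prescribes the multiplicities.

**Example 5.6.** Let $K$ be the maximal tame extension of the perfect hull of $\mathbb F_p((t_1))\cdots((t_n))$. The argument for the spaces $U_i$ shows that its defect chain has $n$ points, each with $m=\infty$. By Theorem 5.5(1), this description axiomatizes the theory of $K$ within the class of perfect fields considered there. So $K$ is decidable.

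The principles of Section 4 hold however the levels are arranged. Isolation is first needed in the Claim in Proposition 5.3.

**Question 5.7.** When levels accumulate, which pro-$p$ groups occur as quotients of $R$ by the closure of an increasing union of groups $R_{\mathfrak p}$? Does Theorem 5.5(3) remain true without isolation?
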